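\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Existence results for the $SU(4)$ Toda system on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
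\maketitle

\begin{abstract}
\noindent We study the $SU(n+1)$ Toda system
$$-\Delta u_i=\sum_{j=1}^na_{ij}\rho_j\left(\frac{h_je^{u_j}}{\int h_je^{u_j}\,\mathrm dV_g}-1\right),\qquad i=1,\dots,n,$$
on a Riemannian two-sphere. For $n=3$ we prove that it has a solution for all smooth positive $h_i$ and all positive $\rho_i\notin4\pi\N$. For arbitrary $n$ we give two sufficient conditions which involve only $\rho$. The proofs combine Smith theory with a fixed point index in a cone of functions whose consecutive components are rearranged in opposite directions. This index is computed explicitly.
\end{abstract}

\section{Introduction}

Let $(\Sigma,g)$ be a closed surface of unit area. Let $A=(a_{ij})$ be the Cartan matrix of $SU(n+1)$, whose only non-zero entries are $a_{ii}=2$ and $a_{i,i\pm1}=-1$. Given smooth positive potentials $h_i$ and masses $\rho_i>0$, the Toda system reads
\begin{equation}\label{toda}
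-\Delta u_i=\sum_{j=1}^na_{ij}\rho_j\left(\frac{h_je^{u_j}}{\int_\Sigma h_je^{u_j}\,\mathrm dV_g}-1\right),\qquad i=1,\dots,n.
\end{equation}
It generalizes the Pl\"ucker formulas for holomorphic curves in $\mathbb{CP}^n$, and it is a limit of the equations for non-abelian Chern--Simons vortices.

Solutions are critical points of an energy which is coercive when all $\rho_i<4\pi$ \cite{jw}. For larger masses it can be unbounded from below, but the set of solutions stays compact as long as no $\rho_i$ lies in $4\pi\N$ \cite{lyz}. We call such masses \emph{non-critical}. The basic question is whether \eqref{toda} is solvable for all potentials and all non-critical masses.

For $n=1$ the answer is yes on every surface \cite{dj}. The sphere is already the delicate case there, because the Leray--Schauder degree vanishes for $\rho_1>8\pi$ \cite{cl03}.

For $n=2$ the answer is yes in positive genus \cite{bjmr}. The proof keeps the two components apart by placing them on two disjoint curves onto which $\Sigma$ retracts. The sphere has no such curves, and the collisions between the components have to be analysed. This was done with improved Moser--Trudinger inequalities when one mass is below $4\pi$ \cite{jlw,mn}, when both lie in $(4\pi,8\pi)$ \cite{mr}, and when one of them does \cite{jkm}. Battaglia and Malchiodi \cite{bm} carried out such an analysis for small masses in the presence of singular sources, and they showed that sources can destroy solvability. The degree for $n=2$ has recently been computed for all non-critical masses \cite{llwyz}. On the sphere it is zero outside a bounded set of masses. For $n\ge3$ we know of no published existence result on the sphere, for general potentials, that allows two consecutive masses to be large.

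Our main result answers the question for $SU(4)$ on the sphere.

\begin{theorem}\label{main}
Let $\Sigma=\Sp$ with any metric, and let $n=3$. Then \eqref{toda} has a solution for all smooth positive $h_1,h_2,h_3$ and all positive $\rho_1,\rho_2,\rho_3\notin4\pi\N$.
\end{theorem}

It follows from two results which hold in every rank.

\begin{theorem}\label{tetra}
Let $\Sigma=\Sp$ and let $\rho$ be non-critical. If no two consecutive masses $\rho_i,\rho_{i+1}$ both exceed $16\pi$, then \eqref{toda} has a solution for all smooth positive potentials.
\end{theorem}

For the second one we use formal variables $X=(X_1,\dots,X_n)$ and the polynomials
$$D=\prod_{1\le i\le j\le n}(1-X_iX_{i+1}\cdots X_j),\qquad P_m=\prod_{i=1}^n(1-X_i^m).$$

\begin{theorem}\label{crit}
Let $\Sigma=\Sp$, let $\rho$ be non-critical and set $k_i=\lfloor\rho_i/4\pi\rfloor$. Suppose that, for some prime power $m\ge n$, the coefficient of $X^k$ in the power series
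$$\frac{D^2}{P_1P_m}$$
is not zero. Then \eqref{toda} has a solution for all smooth positive potentials.
\end{theorem}

If $m$ is large, the coefficient equals $1$ for all $k\in m\N^n$. So Theorem \ref{crit} covers a set of masses of positive density in every rank. However, for $n\ge4$ the two theorems leave out infinitely many $k$, and we do not settle the question there. Singular sources are not treated either.

The proof does not describe the low sublevels of the energy. If \eqref{toda} has no solution for one choice of the potentials, then a certain space $\cX$, built from the round sphere with constant potentials, is acyclic. By Smith theory its fixed set under any $p$-group of rotations is acyclic modulo $p$. To contradict this we need an invariant of the symmetric problem that is finer than its degree.

Such an invariant comes from the signs of $A$. Consider functions which are invariant under the rotation by $2\pi/m$ about an axis. On each parallel, rearrange the even components around one set of $m$ meridians and the odd components around the meridians halfway between. This lowers the energy. The homology of the problem restricted to the resulting convex cone is therefore a direct summand of the homology of the symmetric problem. We show that the fixed point index in this cone has the generating function in Theorem \ref{crit}. For $n=3$, congruences modulo $2$ and $3$ show that it is non-zero in all the cases left by Theorem \ref{tetra}. That theorem is proved with the tetrahedral group.

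Several ingredients come from earlier work. The use of holonomy to quantize masses goes back to \cite{jlw}. The descent map of Section \ref{s:top} is a discrete version of Lucia's deformation \cite{lu}, and the passage to densities is Toland's duality \cite{to}. Excluding acyclicity by a $p$-group with a cyclic extension is the method of \cite{kss}. A splitting of a degree into local problems of Gelfand type also appears in \cite{ahwz}. The last step of Section \ref{s:ind} is modelled on the Casimir argument for the Weyl--Kac formula \cite{kac}.

Section \ref{s:prel} contains notation, compactness results and the rearrangement. Section \ref{s:top} studies the space $\cX$, and Section \ref{s:ind} computes the index. The three theorems are proved in Section \ref{s:proof}.

\section{Notation and preliminaries}\label{s:prel}

\subsection{Notation}

By uniformization we may write $g=e^{2\omega}g_0$, with $g_0$ round of area one. Let $-\Delta_{g_0}\psi=1-e^{2\omega}$. The substitution $u_i=v_i+(A\rho)_i\psi$ turns \eqref{toda} into the same system for $g_0$, with potentials $h_ie^{2\omega+(A\rho)_i\psi}$. So we only consider the round metric. We view $\Sp$ as the unit sphere of $\R^3$, with height $x_3$ and longitude $\theta$. Integrals are taken with respect to the area measure $\mathrm dV$ of total mass one.

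We take $0\in\N$ and put $r=\rho/4\pi$. Non-critical masses lie in the cells $\cQ_k=k+(0,1)^n$, $k\in\N^n$. Products and inequalities between vectors are meant componentwise. For a vector $f$ of non-negative functions, $|f|=\sum_if_i$. We set
$$q(\sigma)=\frac12\,\sigma\cdot A\sigma-\sum_i\sigma_i,\qquad\sigma\in\R^n.$$

Let $\cG$ be the operator with kernel $G(x,y)=-2\log|x-y|+c_0$, where $c_0$ makes the average zero. Then $-\Delta\cG f=4\pi(f-\int f)$. Let $\cH$ be the space of $u\in H^1(\Sp)^n$ with zero average, with the scalar product
$$\langle u,v\rangle=\frac1{4\pi}\sum_{i,j}(A^{-1})_{ij}\int\nabla u_i\cdot\nabla v_j,\qquad\text{so that}\qquad\langle A\cG f,v\rangle=\sum_i\int f_iv_i.$$
Define
$$F_i(u)=\frac{r_ih_ie^{u_i}}{\int h_ie^{u_i}},\qquad T(u)=A\cG F(u),\qquad I(u)=\sum_ir_i\log\int h_ie^{u_i}.$$
The functional $I$ is convex and its gradient is $T$. By the Moser--Trudinger inequality $T$ is completely continuous. Its fixed points are the solutions of \eqref{toda} with zero average.

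We use the fixed point index of completely continuous maps on relatively open subsets of closed convex sets \cite{gd}. It is defined when the fixed point set is compact, and it has the additivity, homotopy, product and commutativity properties. If $T$ preserves a closed convex cone $\cK$, we write $\ind(T,\cK)$ for the index of all its fixed points in $\cK$.

\subsection{Compactness results}

We need a local form of the compactness theorem of \cite{lyz}, for which we give a direct proof. Fix $\eta=1/8$. The first lemma is the estimate of Brezis and Merle \cite{brm}.

\begin{lemma}\label{bm}
Let $O\subset\Sp$ be open and $O'\Subset O$. If $f\ge0$, $\int|f|\le R$ and $\int_O|f|\le\eta$, then $\int_{O'}e^{2|(A\cG f)_i|}\le C(O,O',R)$. The same holds for any kernel bounded in absolute value by $|G|$.
\end{lemma}

\begin{proof}
On $O'$ we have $|(A\cG f)_i(x)|\le C+4\int_O\log\frac2{|x-y|}\,|f|(y)\,\mathrm dV(y)$. Apply Jensen's inequality, noting that $|x-y|^{-8\eta}$ is integrable.
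\end{proof}

We next consider bounded densities $f\ge0$ on $\Sp$ which satisfy, in an open set $O$,
\begin{equation}\label{loc}
f_i=c_i\,e^{\varphi_i+(A\cG f)_i},\qquad c_i\ge0\text{ constant},\quad\varphi_i\in C^1(O).
\end{equation}
For a smooth vector field $\xi$ with compact support in $O$ we have $\int\dv(f_i\xi)=0$. Summing over $i$ and using the symmetry of $A$ gives the Poho\v zaev identity
\begin{equation}\label{poho}
\sum_i\int(\dv\xi+\xi\cdot\nabla\varphi_i)f_i=\sum_{i,j}a_{ij}\iint\kappa_\xi(x,y)f_i(x)f_j(y),
\end{equation}
where
$$\kappa_\xi(x,y)=\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}.$$
The kernel $\kappa_\xi$ is bounded by the Lipschitz constant of $\xi$. Suppose that a sequence of solutions converges weakly to a finite sum $\sum_x\sigma(x)\delta_x$, and that $\xi(x)=0$ and $\mathrm d\xi(x)=\mathrm{Id}$ at each of these points. Then \eqref{poho} gives
\begin{equation}\label{poholim}
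\sum_i\int(\xi\cdot\nabla\varphi_i)f_i\longrightarrow2\sum_xq(\sigma(x)).
\end{equation}

\begin{proposition}\label{conc}
Let $f^\nu$ solve \eqref{loc}, with $\varphi^\nu$ bounded in $C^1(O)$, and let $f^\nu\mathrm dV$ converge weakly to a finite vector measure $\mu$ on $\Sp$. Let $\mathcal S$ be the set of atoms of $\mu$ in $O$.
\begin{itemize}
\item[(a)] The constants $c_i^\nu$ are bounded, and $\mu(\{\bar x\})\in\N^n$ for all $\bar x\in\mathcal S$. In particular $\mathcal S$ is finite. Moreover $f_i^\nu\le Cc_i^\nu$ on each compact subset of $O\setminus\mathcal S$.
\item[(b)] For each $\bar x\in\mathcal S$ there is $i$ with $\mu_i(\{\bar x\})>0$ and $c_i^\nu\to0$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\cG f^\nu$ is bounded in $L^1$, Jensen's inequality bounds $c_i^\nu$. Near a point of $O\setminus\mathcal S$, Lemma \ref{bm} bounds $f^\nu$ in $L^2$ and hence $\cG f^\nu$ in $L^\infty$. This gives the last claim of (a).

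Let $\bar x\in\mathcal S$ and $\sigma=\mu(\{\bar x\})$. Take a conformal coordinate $z$ centered at $\bar x$, on a disk $B\Subset O$, and write $B_s=\{|z|<s\}$. We omit the index $\nu$. Define $b_i\ge0$ and $w_i$ by
$$f_i\,\mathrm dV=\pi^{-1}b_i^2\,\mathrm d^2z,\qquad w_i(z)=-2\int_B\log|z-z'|\,f_i(z')\,\mathrm dV(z'),$$
and let them vanish for $i=0,n+1$. Then $-\Delta_zw_i=4b_i^2$ and $b_i^2=c_ie^{\psi_i+(Aw)_i}$, where $\nabla\psi_i$ is uniformly bounded on a smaller disk. In particular $b_i\in C^1$ and $w_i\in C^2$. With matrix units $E_{ij}$, $0\le i,j\le n$, set
$$U=\frac12\sum_{j=0}^n\partial_z(w_j-w_{j+1})E_{jj}+\sum_{i=1}^nb_iE_{i,i-1}.$$
The form $U\mathrm dz-U^*\mathrm d\bar z$ is a unitary connection, with curvature
$$-\left(\partial_{\bar z}U+\partial_zU^*+[U,U^*]\right)\mathrm dz\wedge\mathrm d\bar z.$$
The matrix in brackets is Hermitian and tridiagonal. Its diagonal entries are $\frac14\Delta_z(w_j-w_{j+1})+b_j^2-b_{j+1}^2=0$. Its entry $(i,i-1)$ is $\partial_{\bar z}b_i-\frac12b_i\partial_{\bar z}(Aw)_i=\frac12b_i\partial_{\bar z}\psi_i$.

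By the Cauchy--Schwarz inequality the curvature has $L^1$ norm at most $Cs$ on $B_s$. Hence the holonomy around $\partial B_s$ is within $Cs$ of the identity. The diagonal part of the connection has holonomy $\mathrm{diag}(e^{\pm2\pi\sqrt{-1}(m_{j+1}-m_j)})$, where $m_j=\int_{B_s}f_j$ and $m_0=m_{n+1}=0$. The two holonomies differ by at most $C\int_{\partial B_s}\sum_ib_i$. For small $\delta$ we can choose $s\in(\delta,2\delta)$ such that this integral is at most $C(\int_{B_{2\delta}\setminus B_\delta}|f|)^{1/2}$. Letting $\nu\to\infty$ and then $\delta\to0$, we find that $\sigma_1$ and all $\sigma_{j+1}-\sigma_j$ are integers. This proves (a).

Now use \eqref{poho} with the radial field $\xi=\chi(|z|/\delta)z$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Its Lipschitz constant is bounded in $\delta$. On $B_\delta$ we have $\dv\xi=2+o(1)$ and $\kappa_\xi=1+o(1)$. If one point lies outside $B_{\sqrt\delta}$, then $\kappa_\xi=O(\sqrt\delta)$. The mass of $B_{\sqrt\delta}\setminus B_\delta$ disappears in the double limit. Hence $q(\sigma)=0$, that is $\sum_i\sigma_i((A\sigma)_i-2)=0$. So there is $i$ with $\sigma_i>0$ and $(A\sigma)_i\ge2$.

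The average of $(A\cG\mu)_i$ on $\partial B_s$ is $(2(A\sigma)_i+o(1))\log\frac1s$. By Jensen's inequality $e^{(A\cG\mu)_i}$ is not integrable near $\bar x$. Since $\cG f^\nu\to\cG\mu$ in $L^1$, Fatou's lemma forces $c_i^\nu\to0$.
\end{proof}

Taking $O=\Sp$ we obtain the following.

\begin{corollary}\label{cpt}
Let $u^\nu=T(u^\nu)$, with masses $r^\nu\to r\in[0,\infty)^n$ and with $\log h^\nu$ bounded in $C^1$. If $\|u^\nu\|\to\infty$, then along a subsequence some $F_i(u^\nu)$ converges to a non-zero sum of Dirac masses with integer weights. In particular $r_i$ is a positive integer.
\end{corollary}

\subsection{Alternating functions}

Let $m\ge1$, and let $\Z_m$ act by rotations about the vertical axis. We call a vector $v=(v_1,\dots,v_n)$ of functions \emph{alternating} if, on almost every parallel, each $v_i$ is even and $2\pi/m$-periodic in $\theta$, and $(-1)^iv_i$ is non-increasing on $[0,\pi/m]$. Any $\Z_m$-invariant $f\in L^2(\Sp)^n$ has an alternating rearrangement $f^*$, taken on each parallel separately. The map $f\mapsto f^*$ is continuous in $L^2$.

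\begin{lemma}\label{alt}
If $f$ is alternating, so is $A\cG f$. If $f$ is $\Z_m$-invariant, then $\|A\cG f^*\|\ge\|A\cG f\|$.
\end{lemma}

\begin{proof}
On two distinct parallels $|x-y|^2=\alpha(1+\beta^2-2\beta\cos(\theta-\theta'))$, with $\alpha>0$ and $0\le\beta<1$. Up to a constant, the average of $G$ over $\Z_m$ is therefore
$$-\frac1m\log\left(1+\beta^{2m}-2\beta^m\cos m(\theta-\theta')\right).$$
This is a symmetric decreasing function on the circle $\R/\frac{2\pi}m\Z$. Convolution with it preserves symmetric decreasing functions, so $\cG f$ is alternating if $f$ is.

Put $\tilde f_i=(-1)^if_i$. Then $(-1)^i(A\cG f)_i=\sum_j|a_{ij}|\,\cG\tilde f_j$, which proves the first claim. Also
$$\|A\cG f\|^2=\sum_{i,j}|a_{ij}|\int\tilde f_i\,\cG\tilde f_j.$$
Passing from $f$ to $f^*$ replaces each $\tilde f_i$ by its symmetric decreasing rearrangement on the parallels. By the Riesz inequality on the circle \cite{bt}, no term of the sum decreases.
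\end{proof}

Let $\cK_m\subset\cH$ be the closed convex cone of alternating vectors. If the potentials depend only on $x_3$, then $T$ preserves $\cK_m$. We define
$$d_m(k)=\ind(T,\cK_m),\qquad r\in\cQ_k.$$
By Corollary \ref{cpt} this number depends neither on $r\in\cQ_k$ nor on such potentials.

\section{The topology of the space $\cX$}\label{s:top}

For a group $\Gamma$ of rotations, $\cH^\Gamma$ is the space of $\Gamma$-invariant elements of $\cH$. In this section we prove the following.

\begin{theorem}\label{top}
Let $r\in\cQ_k$, and suppose that \eqref{toda} has no solution for some potentials $h$. Then $d_m(k)=0$ for every prime power $m$. Moreover, for constant potentials, $\ind(T,\cH^\Gamma)=0$ for every finite group $\Gamma$ of rotations whose order is a prime power.
\end{theorem}

We assume its hypothesis throughout the section. By Corollary \ref{cpt} we can fix $\lambda\in(0,1)$ such that $\lambda r\in\cQ_k$ and the system with potentials $h$ and masses $\tau r$ has no solution for $\tau\in[\lambda,1]$. Objects built from $h$ carry a superscript $h$. All others refer to the potentials $h_i\equiv1$.

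Put $J_\tau(u)=\frac12\|u\|^2-\tau I(u)$. Let $\Theta(u)$ be the point of the segment $[\lambda T(u),T(u)]$ closest to $u$. The map $\Theta$ is completely continuous, and its fixed points are the solutions of $u=\tau T(u)$ with $\tau\in[\lambda,1]$.

Let $Z=\Theta(u)-u$. For $\tau\in[\lambda,1]$, the definition of $\Theta$ gives $\langle u-\tau T(u),Z\rangle\le-\|Z\|^2$. Since $I$ is convex, it follows that
\begin{equation}\label{desc}
J_\tau(u+tZ)\le J_\tau(u)-\frac t2\|Z\|^2,\qquad t\in[0,1],\ \tau\in[\lambda,1].
\end{equation}
We also have $J_\lambda-\lambda J_1=\frac{1-\lambda}2\|u\|^2$. So a set on which $J_\lambda$ is bounded above and $J_1$ is bounded below is bounded. Together with \eqref{desc} this gives an alternative for each orbit of $\Theta$:
\begin{equation}\label{orbit}
\text{either }J_1(\Theta^j(u))\to-\infty,\text{ or the orbit accumulates at a fixed point.}
\end{equation}
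All of this also holds for $\Theta^h$, which has no fixed points.

The fixed points of $\Theta$ form a compact set. Choose $a,b$ such that $J_1>a$ and $J_\lambda<b$ on this set. Put $\cL=\{J_1<a\}$ and $\cN=\{J_\lambda<b\}$, and define the open subset of $\cH\times\R$
$$\cX=\big(\cN\times(-\infty,0)\big)\cup\big((\cN\cap\cL)\times\R\big)\cup\big(\cH\times(1,\infty)\big).$$
This is a model for the mapping cone of the inclusion $\cN\cap\cL\subset\cN$. Its reduced homology is $H_*(\cN,\cN\cap\cL)$. For a closed convex cone $\cK$ we put $\cX_\cK=\cX\cap(\cK\times\R)$.

\begin{lemma}\label{acyc}
The space $\cX$ is acyclic.
\end{lemma}

\begin{proof}
By \eqref{desc}, the iterates of $\Theta$ are homotopic to the identity through maps which preserve $\cN$ and $\cL$. By \eqref{orbit}, every compact set is sent into the open set $\cN\cup\cL$ by some iterate. Hence $H_*(\cH,\cN\cup\cL)=0$, and by excision $H_*(\cN,\cN\cap\cL)\cong H_*(\cH,\cL)$.

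Let $C=\sup|J_1-J_1^h|$, which is finite, and take a relative cycle of $(\cH,\cL)$. There are no fixed points in $\cL$. So an iterate of $\Theta$ moves the boundary of the cycle into $\{J_1<a-2C\}$, which is contained in $\{J_1^h<a-C\}\subset\cL$. An iterate of $\Theta^h$ then moves the whole cycle into $\{J_1^h<a-C\}$, and its boundary stays in this set during the homotopy. Thus $H_*(\cH,\cL)=0$.
\end{proof}

\begin{lemma}\label{euler}
The identity of $\cX$ is homotopic to a map $\Psi$ whose image has compact closure in $\cX$. The homotopy commutes with rotations. It preserves $\cX_\cK$ for each closed convex cone $\cK$ with $T(\cK)\subset\cK$. For such a cone, $\cX_\cK$ has finitely generated homology and
$$\chi(\cX_\cK)=1+\ind(T,\cK).$$
\end{lemma}

\begin{proof}
For $(u,s)\in\cX$ let $\zeta=4s_++(a-J_1(u))_+$ and $\beta=\min\{1,(4-\zeta)_+\}$. Define
$$\Psi(u,s)=\big(\beta\,\Theta(u),\ \min\{\zeta-1,2\}\big).$$
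The homotopy has three linear steps. First move $s$ to $\min\{\zeta-1,2\}$. If $u\notin\cN\cap\cL$, this takes $s>1$ to $2$ and $s<0$ to $-1$, so the path stays in $\cX$. Next move $u$ to $\Theta(u)$, which is allowed by \eqref{desc}. Finally multiply by $\beta$, which differs from $1$ only at height $2$.

If $\zeta\ge4$, then $\Psi(u,s)=(0,2)$. If $\zeta<4$, then $u\in\cN$ and $J_1(u)>a-4$, so $u$ lies in a bounded set. The image of $\Psi$ is thus relatively compact in $\cH\times\R$.

Suppose that $u_j\in\cN$ and $\Theta(u_j)\to v$. If $J_\lambda(v)=b$, then \eqref{desc} gives $\Theta(u_j)-u_j\to0$, so $v$ is a fixed point, against the choice of $b$. Hence $v\in\cN$. In the same way $v\in\cL$ if all $u_j\in\cL$. Since $0<\zeta<3$ implies $u\in\cN\cap\cL$, the closure of the image lies in $\cX$.

For the same reason, $\Psi$ has no fixed points with $0<\zeta<3$. One fixed point is $(0,2)$, near which $\Psi$ is constant. The others are the points $(u,-1)$ with $u=\Theta(u)$, near which $\Psi=(\Theta,-1)$. So the total index of $\Psi$ on $\cX_\cK$ is $1+\ind(\Theta,\cK)$. The linear homotopy from $\Theta$ to $T$ shows that $\ind(\Theta,\cK)=\ind(T,\cK)$.

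The set $\cX_\cK$ is open in a closed convex set, so it is an absolute neighbourhood retract. A compact self-map of such a space factors up to homotopy through a finite polyhedron, and its total index equals its Lefschetz number \cite{gd}. As $\Psi$ is homotopic to the identity, the last statement follows.
\end{proof}

\begin{lemma}\label{smith}
If $\Gamma$ is a finite $p$-group of rotations, then the fixed set $\cX^\Gamma=\cX_{\cH^\Gamma}$ is $\F_p$-acyclic.
\end{lemma}

\begin{proof}
By induction we may assume that $\mathcal Y=\cX^{\Gamma'}$ is $\F_p$-acyclic, where $\Gamma'$ is a normal subgroup of index $p$. The quotient $\Z_p$ acts on $\mathcal Y$.

We use the localization theorem \cite[Theorem 4.2]{qu}. For a compact $\Z_p$-space, it says that restriction to the fixed set is an isomorphism in equivariant \v Cech cohomology with coefficients $\F_p$, once the generator of $H^2(B\Z_p)$ is inverted. By Lemma \ref{euler}, the identity of $\mathcal Y$ factors up to equivariant homotopy through the compact set $\overline{\Psi(\mathcal Y)}$. A retract of an isomorphism is an isomorphism, so the theorem holds for $\mathcal Y$ too.

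The equivariant cohomology of $\mathcal Y$ is $H^*(B\Z_p)$, and that of $\cX^\Gamma$ is $H^*(\cX^\Gamma)\otimes H^*(B\Z_p)$. Hence $H^*(\cX^\Gamma;\F_p)$ has dimension one.
\end{proof}

\begin{lemma}\label{retr}
The inclusion $\cX_{\cK_m}\subset\cX^{\Z_m}$ has a left homotopy inverse.
\end{lemma}

\begin{proof}
Let $u\in\cH^{\Z_m}$ be non-zero, and put $f=F(u)$ and $w=A\cG f^*$. By Lemma \ref{alt}, $w\in\cK_m$ and $\|w\|\ge\|T(u)\|$. Also $T(u)\ne0$, because $f$ is not constant. Set $S(u)=\|u\|\,w/\|w\|$ and $S(0)=0$. The map $S$ is continuous.

Let $\mathcal E(f)=\sum_i\int f_i\log(f_i/r_i)$, so that $\mathcal E(f^*)=\mathcal E(f)$. Jensen's inequality gives $I(v)\ge\sum_i\int f_i^*v_i-\mathcal E(f^*)$ for every $v$. Therefore
$$I(S(u))\ge\|u\|\|w\|-\mathcal E(f)\ge\langle u,T(u)\rangle-\mathcal E(f)=I(u).$$
Since $\|S(u)\|=\|u\|$, the map $S$ increases none of the $J_\tau$. So $(u,s)\mapsto(S(u),s)$ sends $\cX^{\Z_m}$ into $\cX_{\cK_m}$.

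If $u\in\cK_m$, then $w=T(u)$ and $\langle T(u),S(u)-u\rangle\ge0$. By convexity, on the segment from $u$ to $S(u)$ the norm is at most $\|u\|$ and $I$ is at least $I(u)$. This segment gives a homotopy to the identity of $\cX_{\cK_m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{top}]
By Lemma \ref{smith}, $\chi(\cX^\Gamma)=1$. If $m$ is a power of $p$, then $\cX_{\cK_m}$ is $\F_p$-acyclic by Lemmas \ref{smith} and \ref{retr}, so $\chi(\cX_{\cK_m})=1$. Lemma \ref{euler} concludes the proof.
\end{proof}

\section{Computation of the index}\label{s:ind}

\begin{theorem}\label{index}
For every integer $m\ge n$,
$$\sum_{k\in\N^n}d_m(k)X^k=\frac{D^2}{P_1P_m}.$$
\end{theorem}

We compute $d_m$ twice, using very steep potentials. The first potential has a peak at one pole and a well at the other. The second has a ridge along the equator and two wells. In each case the index splits into local contributions. That of the ridge can be found directly. Those of the peak and of the well vanish on opposite sides of the ellipsoid $\{q=0\}$, and this determines them.

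Fix $K\in\N$. In this section multi-indices range over $\{0,\dots,K\}^n$, and power series are taken modulo the powers $X_i^{K+1}$. All densities will satisfy $\int|f|\le R:=2n(K+m+1)$.

\subsection{Localized solutions}

Let $\phi^2=-x_3^2$. Let $\phi^1$ be a smooth function of $x_3\in[-1,1]$ with positive derivative, equal to $-x_3^2$ for $x_3\le-\frac12$ and to $0$ at $x_3=1$. Let $\phi=\phi^\ell$, with $\ell=1$ or $2$. Its critical heights are $\pm1$, and also $0$ if $\ell=2$. If $\mathrm d(x)$ is the distance from $x_3$ to these heights, put
$$\Omega=\{\mathrm d\le1/4\},\qquad Y=\{\mathrm d\ge1/16\},\qquad Y'=\{\mathrm d\ge1/8\}.$$
We call the components of $\Omega$ \emph{zones}. The \emph{top zone} $\Omega_0$ contains the maximum points of $\phi$. The other zones $\Omega_1,\dots,\Omega_\ell$ are the \emph{wells}. Up to a reflection, the wells and the restriction of $\phi$ to them are the same in both cases.

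For a rotation invariant set $B$, let $\cC(B)$ be the cone of non-negative alternating $f\in L^2(\Sp)^n$ which vanish outside $B$. For $s\in[0,1]$, let $\cG_s$ have kernel $sG$ when $x$ and $y$ lie in different zones, and $G$ otherwise. The proof of Lemma \ref{alt} shows that $A\cG_s$ preserves alternating vectors.

Let $\Lambda>0$. A \emph{localized solution} is an $f\in\cC(\Sp)$ with $\int|f|\le R$ and $\int_Y|f|\le\eta$ such that
\begin{equation}\label{model}
f_i=c_i\,e^{\Lambda\phi+(A\cG_sf)_i}.
\end{equation}
Here $c_i\ge0$ is constant on each zone and on $\Sp\setminus\Omega$, and $c_i\le\max\{1,c_i|_{\Omega_0}\}$ everywhere. If $s<1$ we require $c_i=0$ outside $\Omega$. On each zone $\cG_sf-\cG f$ is bounded in $C^1$, so \eqref{model} has the form \eqref{loc} in its interior.

\begin{lemma}\label{isol}
There are $C,\delta>0$, independent of $\Lambda$, such that every localized solution satisfies
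$$\int_{Y'}|f|\le Ce^{-\delta\Lambda},\qquad\int_{\Sp\setminus Y'}|\nabla\phi|^2|f|\le\frac C\Lambda.$$
In particular $\int_Y|f|<\eta/4$ if $\Lambda$ is large.
\end{lemma}

\begin{proof}
Choose $\delta$ so small that $\phi\le-2\delta$ on $Y'$ and $\{\phi>-\delta\}\subset\Omega_0$. Jensen's inequality on the latter set gives $c_i|_{\Omega_0}\le Ce^{\delta\Lambda}$. So $c_i\le Ce^{\delta\Lambda}$ everywhere, and the first estimate follows from Lemma \ref{bm}.

For the second, apply \eqref{poho} in each zone with $\xi=\chi\nabla\phi$. Here $\chi\ge0$ is a function of $x_3$, supported in the interior of $\Omega$ and equal to $1$ outside $Y'$.
\end{proof}

From now on $\Lambda$ is large. We put $\mathcal U=\{f:\int_Y|f|<\eta\}$, so that no localized solution lies on $\partial\mathcal U$.

\begin{lemma}\label{zone}
Fix $\Lambda$. Every sequence of localized solutions has a subsequence with the following properties.
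\begin{itemize}
\item[(a)] Outside $\Omega$ we have $f_i\le Cc_i\le C$.
\item[(b)] If $c_i\to0$ on a zone, then the integral of $f_i$ over it tends to an integer. For the equatorial zone this integer is a multiple of $m$.
\item[(c)] If $f$ is not uniformly bounded on a zone, then there is $i$ such that $c_i\to0$ on this zone and the integer in (b) is positive.
\end{itemize}
\end{lemma}

\begin{proof}
In the interior of $Y$, which contains the closure of $\Sp\setminus\Omega$, Lemma \ref{bm} gives local bounds for $f$ in $L^2$ and hence for $\cG_sf$ in $L^\infty$. In the interior of each zone apply Proposition \ref{conc}. In the equatorial zone the atoms form $\Z_m$-orbits of $m$ points.
\end{proof}

For $f$ supported in one zone, let $e(f)$ be the restriction of $e^{\Lambda\phi+A\cG f}$ to that zone. We define two kinds of local index.

For $r\in\cQ_k$, let $M_k^\ell$ be the index in $\cC(\Omega_0)\cap\mathcal U$ of the map
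\begin{equation}\label{topmap}
f\longmapsto r\,\frac{e(f)}{\int e(f)}.
\end{equation}
By Lemmas \ref{isol} and \ref{zone}, it is well defined and independent of $r\in\cQ_k$.

Next consider a localized solution on a well. By Lemma \ref{zone}(b), if its constants $c_i$ are small enough, then $\int f$ is as close as we wish to a point of $\N^n$. For small $\e>0$, let $W_j$ be the index of
$$f\longmapsto\e\,e(f)\qquad\text{in}\qquad\Big\{f\in\cC(\Omega_1)\cap\mathcal U:\ \Big|\int f-j\Big|_\infty<\frac15\Big\}.$$
It is well defined by Lemma \ref{zone}(c). We always choose $\e$ after $\Lambda$, and we use the same $\Lambda$ and $\e$ for $\ell=1,2$. Write $M^\ell=\sum M^\ell_kX^k$ and $W=\sum W_jX^j$.

\subsection{Splitting of the index}

\begin{proposition}\label{split}
If $\Lambda$ is large and $\e$ is small, then $\sum_kd_m(k)X^k=M^1W=M^2W^2$.
\end{proposition}

\begin{proof}
Take $r=k+(\frac12,\dots,\frac12)$ and $h_i=e^{\Lambda\phi}$. By commutativity, $d_m(k)$ is the index of $f\mapsto F(A\cG f)$ in $\cC(\Sp)$. By \eqref{poho} with $\xi=\nabla\phi$, all its fixed points satisfy $\int|\nabla\phi|^2|f|\le C/\Lambda$. So they lie in $\mathcal U$.

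\emph{Step 1: separating the zones.} Consider the maps
$$f\longmapsto r\,\frac{\omega\,e^{\Lambda\phi+A\cG_sf}}{\int\omega\,e^{\Lambda\phi+A\cG_sf}},$$
starting from $\omega\equiv1$ and $s=1$. First lower $\omega$ to $0$ outside $\Omega$. Then lower $s$ to $0$. Finally lower $\omega$ to $\e$ on the wells.

The fixed points in $\overline{\mathcal U}$ are localized solutions. If they were unbounded, Lemma \ref{zone}(c) would give $c_i\to0$ on one zone for some $i$, and hence everywhere. Then $r_i$ would be an integer by (a) and (b). So the index in $\mathcal U$ does not change.

The final map takes values in $\cC(\Omega)=\prod_l\cC(\Omega_l)$, and we restrict it to this cone. Write $f=(f^0,\dots,f^\ell)$ and
$$Z=\int e(f^0),\qquad Z'=\sum_{l\ge1}\int e(f^l),\qquad\sigma=\sum_{l\ge1}\int f^l.$$
The map is then
\begin{equation}\label{gam}
f^0\mapsto\gamma\,e(f^0),\qquad f^l\mapsto\e\gamma\,e(f^l)\quad(l\ge1),\qquad\text{with }\gamma=\frac r{Z+\e Z'}.
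\end{equation}

\emph{Step 2: fixing the masses of the wells.} By Jensen's inequality, $Z$ has a positive lower bound independent of $\e$. Hence, for small $\e$, every fixed point in $\mathcal U$ has $|\int f^l-j^l|_\infty\le\frac1{10}$ for some $j^l\in\N^n$, $l\ge1$. As $\sigma\le r$, the sum $j=\sum_lj^l$ satisfies $j\le k$. So $d_m(k)$ is the sum, over these choices, of the indices in
$$\mathcal V=\Big\{f\in\mathcal U:\ \Big|\int f^l-j^l\Big|_\infty<\frac15\text{ for all }l\ge1\Big\}.$$
On $\overline{\mathcal V}$ the vector $r-\sigma$ stays in a compact subset of $\cQ_{k-j}$. In \eqref{gam}, replace $\gamma$ by
$$\gamma_t=\frac{r-t\sigma}{Z+(1-t)\e Z'},\qquad t\in[0,1].$$
At a fixed point $\sigma=\e\gamma_tZ'$, so $\gamma_t(Z+\e Z')=r$. Thus the fixed points do not depend on $t$, and we may use $\gamma_1=(r-\sigma)/Z$.

\emph{Step 3: decoupling.} For $t\in[0,1]$ consider
$$f^0\mapsto\big(r-(1-t)\sigma-tj\big)\frac{e(f^0)}Z,\qquad f^l\mapsto\e\big((1-t)\gamma_1+t\big)e(f^l).$$
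At a fixed point in $\overline{\mathcal V}$, the constants on the wells are at most $C\e$. So it is a localized solution, and it does not lie on $\partial\mathcal V$. The masses of $f^0$ stay in a compact subset of $\cQ_{k-j}$, so $f^0$ is uniformly bounded by Lemma \ref{zone}. Then $\gamma_1$ is bounded away from zero, and the $f^l$ are uniformly bounded as well.

At $t=1$ the map is a product. By Lemma \ref{isol}, applied in each zone, we may replace $\mathcal V$ by the product of the sets used to define $M^\ell_{k-j}$ and $W_{j^l}$. The index is therefore $M^\ell_{k-j}\prod_lW_{j^l}$.
\end{proof}

\subsection{The local indices}

\begin{lemma}\label{values}
If $\Lambda$ is large and $\e$ is small, the following hold.
\begin{itemize}
\item[(i)] $W_j=0$ whenever $q(j)<0$.
\item[(ii)] $M^1_0=1$, and $M^1_k=0$ whenever $k\ne0$ and $q(k)\ge0$.
\item[(iii)] $M^2=P_m/P_1$.
\end{itemize}
\end{lemma}

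\begin{proof}
Consider localized solutions supported in a polar zone, and let $\Lambda\to\infty$. By Lemma \ref{isol}, along a subsequence they converge to $\sigma$ times the Dirac mass at the pole. Use \eqref{poholim} with the field $\xi=\pm\chi\nabla x_3$ pointing away from the pole, with gradients taken on the unit sphere. It gives $q(\sigma)\ge0$ on a well, where $\xi\cdot\nabla\phi\ge0$. On the top zone of $\phi^1$ it gives $q(\sigma)\le0$.

(i) For large $\Lambda$, every localized solution on a well has $q(\int f)>-\frac12$. For small $\e$, the vector $\int f$ is arbitrarily close to a point of $\N^n$, and $q$ is integer-valued on $\N^n$. So there are no fixed points with masses near $j$ if $q(j)<0$.

(ii) For $k=0$, deform $r$ to $0$, where \eqref{topmap} is constant. Lemma \ref{zone} gives the bounds, so $M^1_0=1$.

Let $k\ne0$ and $q(k)\ge0$. Then $\sum_ik_i((Ak)_i-2)\ge0$, so $(Ak)_i\ge2$ for some $i$. Thus $q$ is strictly increasing in the $i$-th direction at $k$, and there is $r\in\cQ_k$ with $q(r)>0$. For this $r$ and large $\Lambda$, the map \eqref{topmap} has no fixed point in $\mathcal U$.

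(iii) We must show that $M^2_k=1$ if all $k_i<m$, and that $M^2_k=0$ otherwise. By Lemma \ref{zone}, compactness can fail only when some $r_i$ is a positive multiple of $m$. If all $k_i<m$, we deform $r$ to $0$ and get $M^2_k=1$.

Otherwise we raise each $r_i$ almost to the next multiple of $m$. We then have
\begin{equation}\label{big}
\sum_i\frac{r_i}m\left(\frac{r_i}m-1\right)>0.
\end{equation}
Now multiply $e_i(f)$ by $e^{\Lambda'\psi_i}$, where $\psi_i=(-1)^i\cos m\theta$, and raise $\Lambda'$ from $0$ to $\sqrt\Lambda$. The cone is preserved and Lemma \ref{zone} still holds. So does Lemma \ref{isol}: its first bound is multiplied by $e^{2\sqrt\Lambda}$, and the vector field in its proof is orthogonal to $\nabla\psi_i$. Hence the index does not change.

Suppose that fixed points in $\mathcal U$ exist with $\Lambda'=\sqrt\Lambda$ for arbitrarily large $\Lambda$. They concentrate on the equator. On each parallel, $f_ie^{-\Lambda'\psi_i}$ is a non-decreasing function of $\psi_i$. So $f_i$ concentrates at the $m$ points of the equator where $\psi_i=1$, with mass $r_i/m$ at each. Consecutive components concentrate at different points. Take
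$$\xi=\chi\left(x_3\nabla x_3+\frac{\sin2m\theta}{2m}\,\partial_\theta\right),$$
which has $\xi=0$ and $\mathrm d\xi=\mathrm{Id}$ at all these points. We have $\xi\cdot\nabla\phi\le0$. Moreover
$$\int(\xi\cdot\nabla\psi_i)f_i=-\int\chi\,\sin^2m\theta\,\cos m\theta\,(-1)^if_i\le0,$$
as one sees by pairing $\theta$ with $\frac\pi m-\theta$ and using that $f$ is alternating. Then \eqref{poholim} contradicts \eqref{big}. So there are no fixed points for large $\Lambda$, and $M^2_k=0$.
\end{proof}

\begin{lemma}\label{supp}
Let $m\ge n$. Every monomial $X^k$ of $D/P_m$ has $q(k)\ge0$. Every non-constant monomial $X^k$ of $D/P_1$ has $q(k)<0$.
\end{lemma}

\begin{proof}
Identify $k$ with $\sum_ik_i\alpha_i\in\Z^{n+1}$, where $\alpha_i=\mathbf e_i-\mathbf e_{i+1}$ are the simple roots. Let $\varpi=(\frac n2,\frac n2-1,\dots,-\frac n2)$ be half the sum of the positive roots. Then $2q(k)=|\varpi-k|^2-|\varpi|^2$.

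The Vandermonde expansion gives $D=\sum_w\pm X^{\varpi-w\varpi}$, where $w$ runs over the permutations of the coordinates. So the exponents of $D/P_m$ have the form $k=\varpi-w\varpi+m\mu$ with $\mu\in\Z^{n+1}$. For these,
$$2q(k)=m^2|\mu|^2-2m\,w\varpi\cdot\mu\ge m^2|\mu|^2-mn\sum_l|\mu_l|\ge0.$$

The polynomial $D/P_1$ is the product of $1-X^\beta$ over the non-simple positive roots $\beta$. If $k$ is one of its exponents, then $v=\varpi-k=\frac12\sum_{\beta>0}\epsilon_\beta\beta$, with signs $\epsilon_\beta$ which equal $1$ on the simple roots. For a permutation $w$ adapted to the order of the coordinates of $v$,
$$|v|^2\le\frac12\sum_{\beta>0}|v\cdot\beta|=v\cdot w\varpi\le|v||\varpi|.$$
If $q(k)\ge0$, equality holds throughout. Then $v=w\varpi$ and $v\cdot\alpha_i\ge0$ for all $i$. This forces $v=\varpi$, that is $k=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
Deforming $r$ to $0$ gives $d_m(0)=1$. By Proposition \ref{split} and Lemma \ref{values}, $W_0=1$ and $M^1=EW$, where $E=P_m/P_1$. Put $W^*=D/P_m$, so that $EW^*=D/P_1$.

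Suppose that $W\ne W^*$, and let $k$ be a minimal multi-index with $W_k\ne W_k^*$. Then $k\ne0$. Also $q(k)\ge0$, since otherwise both coefficients vanish by Lemmas \ref{values} and \ref{supp}. By the same lemmas, the coefficients of $X^k$ in $EW$ and in $EW^*$ are both zero. But by minimality their difference is $W_k-W^*_k$, a contradiction.

Hence $\sum_kd_m(k)X^k=E(W^*)^2=D^2/(P_1P_m)$. As $K$ was arbitrary, the theorem follows.
\end{proof}

\section{Proofs of the existence results}\label{s:proof}

\subsection{Proof of Theorems \ref{crit} and \ref{tetra}}

Theorem \ref{crit} is immediate from Theorems \ref{top} and \ref{index}. For Theorem \ref{tetra} we use the scalar degree formula of Chen and Lin, which we state for the sphere.

\begin{theorem}[\cite{cl15}]\label{chenlin}
Let $p_1,\dots,p_L\in\Sp$ be distinct, let $\alpha_j>-1$, and put $\tilde h=\prod_j|x-p_j|^{2\alpha_j}$. Suppose that $s>0$ is not the sum of a non-negative integer and of some of the numbers $1+\alpha_j$. Then the Leray--Schauder degree of
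$$-\Delta v=8\pi s\left(\frac{\tilde he^v}{\int\tilde he^v}-1\right)$$
is the sum of the coefficients of the powers $y^b$, $b<s$, in $(1-y)^{2-L}\prod_j(1-y^{1+\alpha_j})$.
\end{theorem}

Let $\mathfrak T$ be the rotation group of a regular tetrahedron. It has order $12$, and its orbits on $\Sp$ have at least $4$ points. It contains a normal subgroup $\mathfrak V\cong\Z_2\times\Z_2$ of index $3$.

\begin{lemma}\label{scalar}
Let $n=1$ and $r\notin\N$. For constant potential, $\ind(T,\cH^{\mathfrak T})$ is not divisible by $3$.
\end{lemma}

\begin{proof}
The quotient map $\Pi:\Sp\to\Sp/\mathfrak T\cong\Sp$ is holomorphic of degree $12$, with three branch values of orders $2,3,3$. Apply Theorem \ref{chenlin} with these points, with $\alpha=(-\frac12,-\frac23,-\frac23)$ and $s=r/12$.

We have $\Pi^*(\tilde h\,\mathrm dV)=h\,\mathrm dV$ with $h$ smooth and positive, and $\Pi^*\mathrm dV=12\,\omega\,\mathrm dV$ with $\omega$ smooth. Modulo constants, $v\mapsto v\circ\Pi+2r\cG\omega$ is an affine isomorphism from $H^1(\Sp)$ onto $\cH^{\mathfrak T}$. It conjugates the fixed point map of Theorem \ref{chenlin} to the map $T$ with potential $he^{-2r\cG\omega}$. By Corollary \ref{cpt} we can deform this potential to a constant through invariant ones.

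Setting $y=t^6$, we find that the index is the coefficient of $t^{\lfloor r/2\rfloor}$ in
$$\frac{(1-t^3)(1-t^2)^2}{(1-t^6)(1-t)}=\frac{1-t^2}{1-t+t^2}\equiv\frac{1-t}{1+t}=1-2t+2t^2-\cdots\pmod3.$$
No coefficient of the last series is divisible by $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tetra}]
Take constant potentials. The set $\mathcal I=\{i:r_i>4\}$ contains no two consecutive indices. Lower $r_i$ to $0$ for all $i\notin\mathcal I$. Along this path the solutions in $\cH^{\mathfrak T}$ are bounded. Otherwise, by Corollary \ref{cpt} and by symmetry, some $r_i$ would be an integer not smaller than $4$.

At the end of the path $T(u)$ depends only on $(u_i)_{i\in\mathcal I}$, and its $i$-th component is $2\cG F_i(u)$ for $i\in\mathcal I$. So $\ind(T,\cH^{\mathfrak T})$ is a product of scalar indices. By Lemma \ref{scalar} it is not divisible by $3$.

The group $\mathfrak T/\mathfrak V\cong\Z_3$ acts on $\cH^{\mathfrak V}$, with fixed space $\cH^{\mathfrak T}$. The degree of a $\Z_p$-equivariant compact perturbation of the identity is congruent modulo $p$ to the degree of its restriction to the fixed space (see \cite{iv}). Hence $\ind(T,\cH^{\mathfrak V})\ne0$. Since $\mathfrak V$ is a $2$-group, Theorem \ref{top} gives a solution for all potentials.
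\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $r\in\cQ_k$. By Theorem \ref{tetra} we may assume that $k_2\ge4$ and $\max\{k_1,k_3\}\ge4$. The system keeps its form when the indices $1$ and $3$ are exchanged, so we may assume that $k_1\ge4$. For $n=3$,
$$B:=\frac{D^2}{P_1}=(1-X_1)(1-X_2)(1-X_3)(1-X_1X_2)^2(1-X_2X_3)^2(1-X_1X_2X_3)^2.$$
The coefficient of $X^k$ in $B/P_m$ is the sum of the coefficients $B_j$ with $j\le k$ and $j\equiv k$ modulo $m$. By Theorem \ref{crit} it is enough to show that this sum is non-zero for $m=3$ or $m=4$. Write $U_i=1-X_i$.

\emph{Case 1: $k_3\ge2$.} Take $m=4$. The degrees of $B$ in $X_1,X_2,X_3$ are $5,7,5$, and $k\ge(2,4,2)$. So every exponent $j$ of $B$ with $j\equiv k$ satisfies $j\le k$. Thus, modulo $2$, the sum is the coefficient of $X^k$ in the image of $B$ in the ring
$$\F_2[X_1,X_2,X_3]/(X_i^4-1)=\F_2[U_1,U_2,U_3]/(U_i^4).$$
In this ring all monomials in $U$ of degree larger than $9$ vanish. Therefore
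$$B=U_1U_2U_3(U_1^2+U_2^2)(U_2^2+U_3^2)(U_1^2+U_2^2+U_3^2)=3\,U_1^3U_2^3U_3^3.$$
Since $U_i^3=1+X_i+X_i^2+X_i^3$, every coefficient is odd.

\emph{Case 2: $k_3\le1$.} Take $m=3$. The coefficient of $X_3^{k_3}$ in $B$ is $B'$ if $k_3=0$ and $-(1+2X_2+2X_1X_2)B'$ if $k_3=1$, where
$$B'=(1-X_1)(1-X_2)(1-X_1X_2)^2.$$
Both polynomials have degree at most $4$ in each variable, and $k_1,k_2\ge4$. So the conditions $j_1\le k_1$ and $j_2\le k_2$ are again automatic. In the ring $\F_3[X_1,X_2]/(X_i^3-1)=\F_3[U_1,U_2]/(U_i^3)$ we have
$$B'=U_1U_2(U_1+U_2)^2=2\,U_1^2U_2^2=2\,(1+X_1+X_1^2)(1+X_2+X_2^2).$$
This element is unchanged under multiplication by $X_1$ or $X_2$. The factor $-(1+2X_2+2X_1X_2)$ therefore multiplies it by $-5\equiv1$. So the sum is congruent to $2$ modulo $3$.

In both cases Theorem \ref{crit} applies, and the proof is complete.\qed

\begin{remark}
The computation of $B'$, together with Theorem \ref{tetra}, also covers all non-critical masses for $n=2$. For $n\ge4$ further ideas are needed. For instance, neither Theorem \ref{tetra} nor Theorem \ref{crit} applies when $n=4$ and $k=(2,0,k_3,k_4)$ with $k_3,k_4\ge4$.
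\end{remark}

\end{document}
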